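\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\F{\mathbb F}
\newcommand\cO{\mathcal O}
\newcommand\cE{\mathcal E}
\newcommand\cR{\mathcal R}
\newcommand\fM{\mathfrak M}
\newcommand\fP{\mathfrak P}
\newcommand\fc{\mathfrak c}
\newcommand\ft{\mathfrak t}
\newcommand\fv{\mathfrak v}
\newcommand\bk{\mathbf k}
\newcommand\bl{\boldsymbol\ell}
\newcommand\ee{\mathbf e}
\newcommand\I{\mathsf I}
\DeclareMathOperator\SW{SW}
\DeclareMathOperator\ev{ev}
\DeclareMathOperator\rk{rank}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\vd{vd}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\title[Vafa-Witten invariants of composite rank]{Nested Hilbert schemes, spectral curves and Vafa-Witten invariants of composite rank}
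\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The $SU(r)$ Vafa-Witten invariants of a surface with a holomorphic 2-form receive one contribution for each factorisation $r=ak$. The two extreme ones come from moduli of sheaves and from nested Hilbert schemes. The others appear only in composite rank.

We compute all of them when semistability implies stability and $H_1(S,\Z)=0$. The answer is a sum, over the sublattices of index $r$ in $\Z+\Z\tau$, of explicit expressions in theta functions and Seiberg-Witten invariants. We show that it satisfies S-duality for every $r$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $(S,H)$ be a smooth polarised complex surface with $H_1(S,\Z)=0$ and $p_g(S)>0$. Set $K=K_S$ and $\chi=\chi(\cO_S)$. Its $SU(r)$ \emph{Vafa-Witten invariants} \cite{TT} are defined by virtual localisation on the moduli space of stable Higgs sheaves $\phi\colon E\to E\otimes K$ with fixed determinant and zero trace. The fixed points for the scaling of $\phi$ are chains
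\[
E_0\longrightarrow E_1\otimes K\longrightarrow\cdots\longrightarrow E_{k-1}\otimes K^{k-1}.
\]
By a cosection argument \cite{Th}, only those in which all the $E_j$ have the same rank $a$ contribute. So there is one contribution for each factorisation $r=ak$.

When $k=1$ it is the virtual Euler characteristic of the moduli space of stable sheaves. When $a=1$ the fixed loci are nested Hilbert schemes, whose virtual cycles Gholampour-Thomas \cite{GT1,GT2} computed as degeneracy classes. Laarakker \cite{La} deduced that this contribution is a product of universal series. Formulae for these two extremes were conjectured for $r\le5$ in \cite{VW,DPS,GK,GKL}, and the case $a=1$, $k=2$ was proved by Arbesfeld-Kool-Laarakker \cite{AKL}.

For prime $r$ there is nothing else, and S-duality is usually only formulated in that case. For composite $r$ there are also the \emph{intermediate} fixed loci with $1<a<r$, which parameterise flags of higher rank sheaves \cite{SY}. We know of no formula, even a conjectural one, for their contribution on a surface of general type. In this paper we compute it. The argument covers the two extremes as well, so it gives the whole invariant in every rank.

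\smallskip\noindent\textbf{The formula.}
Write $\ee(z)=\exp(2\pi\sqrt{-1}\,z)$ and $q=\ee(\tau)$. Let $\eta$ be the Dedekind function, and put
\[
\theta(z|\tau)=\sum_{n\in\Z}(-1)^nq^{\frac12(n+\frac12)^2}\ee\big((n+\tfrac12)z\big),\qquad
\Theta_\ell=\!\!\sum_{\bk\in\Z^r,\ \sum k_\nu=\ell}\!\!q^{\frac12(\sum k_\nu^2-\ell^2/r)}.
\]
The sublattices of index $r$ in $\Lambda=\Z+\Z\tau$ are
\[
\Lambda'=\Z a+\Z a\tau',\qquad\tau'=(k\tau+b)/a,\qquad ak=r,\quad0\le b<a.
\]
Fix one, and set $\vartheta(v)=\theta(v/a|\tau')$ and $\zeta=\vartheta'/(2\pi\sqrt{-1}\,\vartheta)$. For each of the $r-1$ nonzero $\lambda=i+j\tau$ with $0\le i<a$ and $0\le j<k$, we pick a solution $v_\lambda$ of
\begin{equation}\label{node}
\zeta(v_\lambda+\lambda)\ =\ \zeta(v_\lambda)-j/r.
\end{equation}
For $j>0$ take the one with $\ee(v_\lambda/a)\to-j/(k-j)$ as $q\to0$. For $j=0$ take any solutions with $v_{a-i}=-v_i$, except that $v_{a/2}=a\tau'/2$.

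Given a set $I$ of the $\lambda$s, let $v^I_\lambda$ be $v_\lambda+\lambda$ for $\lambda\in I$ and $v_\lambda$ otherwise. Define integers by $\iota_I+\delta_I\tau=\sum_{\lambda\in I}\lambda$, and let $\epsilon$ be $1$ for even $a$ and $0$ for odd $a$. Put
\begin{gather*}
V_I\ =\ \prod_{\lambda<\lambda'}\vartheta\big(v^I_\lambda-v^I_{\lambda'}\big)\Big/\prod_\lambda\vartheta\big(v^I_\lambda\big)^{r-1},\\
u_I\ =\ (-1)^{|I|+\delta_I}\,\ee\Big(\!-\tfrac{(a+\epsilon)\iota_I}{2a}\Big)\,q^{-\delta_I(\delta_I+\epsilon k)/2r}\,V_I.
\end{gather*}
Next take a unimodular lattice with characteristic vector $K$, and vectors $c$ and $\beta=(\beta_\lambda)$ in it. Write $\iota_\beta+\delta_\beta\tau=\sum\lambda\beta_\lambda$, and define
\[
\Phi(c,\beta)\ =\ (-1)^{(b+(a-1)(k-1))\,d\cdot K}\ \ee\Big(\frac{d\cdot\iota_\beta-b\,d^2/2}a\Big)\qquad\text{if }c+\delta_\beta=kd,
\]
and $\Phi=0$ if there is no such $d$. This depends only on $c$ mod $r$. For the lattice $\Z C$ with $C^2=-1$ and $K=C$ we abbreviate $\Phi(\ell C,1_IC)$ to $\varphi_I(\ell)$. Finally let
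\begin{equation}\label{gamma}
\gamma_I\ =\ \frac{\Theta_0}{\eta(\tau)^r}\cdot\frac{u_I}{\sum_Ju_J\,\varphi_J(0)}\,.
\end{equation}
There is one exception. If $a,k,b$ are all even, three of the pairs $\{v_\lambda,v_\lambda+\lambda\}$ run through the three half periods of $\Lambda'$, and the denominator vanishes. We then add a small constant to $\zeta$ near $a/2$, and define $\gamma_I^{-1}$ as the limit when the constant tends to zero.

For minimal $S$ and $c\in H^2(S,\Z)$ we set
\begin{equation}\label{Z}
Z^{a,k,b}_c\ =\ a\left(\frac{(-1)^{a(b+k-1)}}{r\,\eta(\tau')^{12}}\right)^{\!\chi}\ \sum_\beta\ \prod_\lambda\SW(\beta_\lambda)\ \Gamma_\beta\ \Phi(c,\beta).
\end{equation}
If $S$ has general type, the Seiberg-Witten basic classes are $0$ and $K$. So $\beta=1_IK$ for some $I$, and we put $\Gamma_\beta=\gamma_I^{-K^2}$. Otherwise $\Gamma_\beta=1$. On a blow up with exceptional curve $C$ we define $Z^{a,k,b}_{c+\ell C}=\Theta_\ell\,\eta^{-r}Z^{a,k,b}_c$.

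\begin{main}\label{one}
Suppose there are no strictly semistable Higgs sheaves of class $(r,c_1,c_2)$. Set $\Delta=c_2-\frac{r-1}{2r}c_1^2$ and $\vd=2r\Delta-(r^2-1)\chi$. Then $(-1)^{\vd}$ times the contribution of the chains of $k$ sheaves of rank $a$ to the Vafa-Witten invariant is the coefficient of
\[
q^{\Delta-r\chi/2+rK^2/24}\qquad\text{in}\qquad\sum_{b=0}^{a-1}Z^{a,k,b}_{c_1}.
\]
\end{main}

For $r=2$ this is the formula of \cite{VW,DPS}. The first intermediate locus has $a=k=2$. For its sublattice $2\Lambda$, two of the $\gamma_I^{-1}$ vanish. The other six $\gamma_I$ are, up to sign, $\theta_l^4/2\eta^4\theta_j$, where $j\ne l$ run through the three even theta constants.

\smallskip\noindent\textbf{S-duality.}
Let $Z_c$ be the sum of \eqref{Z} over all the sublattices.

\begin{main}\label{two}
For every $r$, the $Z_c$ are meromorphic functions on the upper half plane, and
\[
Z_c(-1/\tau)\ =\ (-1)^{(r-1)\chi}\Big(\frac\tau{\sqrt{-1}}\Big)^{-c_2(S)/2}r^{-b_2(S)/2}\!\!\sum_{w\in H^2(S,\Z/r)}\!\!\ee\Big(\!-\frac{c\cdot w}r\Big)Z_w(\tau).
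\]
\end{main}

This is the transformation law predicted in \cite{VW}. Note that it is a statement about the closed formula. We do not prove that \eqref{Z} also computes the invariants of strictly semistable or twisted Higgs sheaves, and we do not treat the K-theoretic refinement.

\smallskip\noindent\textbf{Comparison trick.}
We first cut a chain into chains of rank one, by a version of Mochizuki's wall crossing \cite{Mo}. The formula of \cite{GT1,GT2} then turns the invariant into an iterated residue of integrals over Hilbert schemes of points.

We never evaluate this residue. Instead we compare its integrand with the one for rank $a$ sheaves on an elliptic surface, where the answer is known. The blow up formula of Nakajima-Yoshioka \cite{NY} shows that the ratio of the two integrands is a rational function of tautological classes. The virtual cycles only see its values at $a$ points, and there we can read it off from a singular spectral curve.

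That the invariants should come from these curves is the physical picture of Donagi-Witten \cite{DW}. Using algebraicity to move a residue to such points goes back to the proof of Witten's conjecture in \cite{GNY}. Fixing universal coefficients by examples and blow ups is a method of G\"ottsche and of Feehan-Leness. The link between nested Hilbert schemes and framed sheaves is that of \cite{AKL}.

\smallskip\noindent\textbf{Notation.}
We write $e(\,\cdot\,)$ for equivariant Euler classes. For a function $g$ and a complex $V$, we let $g(V)$ be the product of $g$ over the Chern roots of $V$. The Higgs field has character $\ft$, with $m=c_1(\ft)$. Series in $q$ may have fractional exponents with bounded denominator.

\section{Chains}
A \emph{chain} is a sequence of torsion free sheaves $E_0,\ldots,E_{k-1}$, possibly zero, with maps $\phi\colon E_j\to E_{j+1}\otimes K$. Its \emph{type} $\alpha$ is the list of their Chern characters. Fix a polynomial $\sigma(n)>0$ of degree at most $1$, and define semistability using
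\[
\mu(E)\ =\ \Big(\sum\chi(E_j(nH))-\sigma\sum j\rk E_j\Big)\Big/\sum\rk E_j.
\]
When $\sigma$ is a small constant and there are no strictly semistable Higgs sheaves, the semistable chains are the Vafa-Witten fixed points.

Fix also a line bundle $L$. A \emph{framing} is a map $s\colon L^{-1}\to E_0$. Given a polynomial $\nu$, call a framed chain $\nu$-semistable if subchains of $E$ have $\mu\le\nu$, while quotient chains which kill $s$ have $\mu\ge\nu$.

The maximal destabilising subsheaf of any $E_j$ generates a subchain whose slope is smaller by at most a constant. So for bounded $\sigma$ and $\nu$, the semistable objects of a given type are bounded \cite[3.3.7]{HL}, and there are finitely many walls. Their stacks have proper good moduli spaces, by the general theory of \cite[\S7]{AHH}; see \cite{Sc} for a GIT construction. On a wall, the Harder-Narasimhan filtrations for the two adjacent chambers define $\Theta$-stratifications.

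We give the stacks their natural derived structures. The tangent complex has class
\[
\sum R\Hom(E_j,E_{j+1}\otimes K)-\sum R\Hom(E_j,E_j),
\]
plus $R\Gamma(E_0\otimes L)$ in the framed case. For unframed chains this is the fixed part of the Vafa-Witten obstruction theory, before removing the trace.

\begin{lem}
The stack of semistable chains is quasi-smooth. So is the stack of $\nu$-semistable framed chains, if $\nu>\mu(K\otimes L^{-1})$.
\end{lem}

\begin{proof}
By Serre duality the higher obstruction space is dual to the space of maps $\psi\colon E_{j+1}\to E_j$ and $\psi'\colon E_0\to K\otimes L^{-1}$ with $[\phi,\psi]=s\psi'$. Taking traces gives $\psi's=0$. So the image of $\psi'$ is a quotient chain which kills $s$ and has $\mu<\nu$. It is therefore zero.

Now $\psi$ is an endomorphism of degree $-1$, and it kills $s$. Its image is both a quotient and a subchain, and as a subchain its $\mu$ is larger by $\sigma$. By semistability it vanishes. The unframed case is this last step.
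\end{proof}

\subsection*{Trivial obstructions}
Each component of the derived Picard scheme of $S$ is a copy of $J=\operatorname{Spec}\operatorname{Sym}\big(H^2(\cO_S)^*[1]\big)$. Suppose one of our stacks $\mathfrak X$ has a quasi-smooth map to $J$, with fibre $\mathfrak X_0$. Filtering $\cO_J$ by degree shows that, for any perfect complex $F$,
\begin{equation}\label{zero}
\chi(\mathfrak X,F)\ =\ \sum_i(-1)^i\binom{p_g}i\chi(\mathfrak X_0,F)\ =\ 0.
\end{equation}
We get maps to $J$ from the line bundles $\bigotimes(\det E_j)^{c_j}$. A collection of them is jointly quasi-smooth unless some nonzero tuple of 2-forms $(\omega_j)$, in the span of the tuples $(c_j\omega)$, satisfies $\omega_j\operatorname{id}=[\phi,\psi]-s\psi'$.

At the generic point of $S$ a chain is a sum of rank one chains supported on intervals, and at most one of these carries the framing. Taking the trace over any other interval $D$ gives
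\begin{equation}\label{interval}
\sum_{j\in D}\omega_j\ =\ 0.
\end{equation}
In particular the total determinant is quasi-smooth on the stack of semistable chains. We call its fibre $\fM_\alpha$. It is also quasi-smooth on the stack $\fP_\alpha$ of $\nu$-semistable framed chains, unless the ranks are $(1,\ldots,1,0,\ldots,0)$.

\begin{lem}\label{van}
If the ranks of $\alpha$ are not constant on an interval and zero outside it, then $\chi(\fM_\alpha,F)=0$. If they are not $(1,\ldots,1,0,\ldots,0)$, then $\chi(\fP_\alpha,F)=0$.
\end{lem}

\begin{proof}
The second claim is \eqref{zero}. For the first, choose $c_j$ with $\sum c_j\rk E_j=0$ but $\sum_{j\in D}c_j\ne0$ for every interval $D$. Suppose $\omega_j=\omega+c_j\omega'$ satisfies \eqref{interval} for each interval of $E$. Summing over them gives $\omega=0$, and then $\omega'=0$. So $\fM_\alpha$ has a quasi-smooth map to $J$.
\end{proof}

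\subsection*{Wall crossing}
We use Halpern-Leistner's localisation theorem \cite[Theorem 5.1]{Ha}, \cite[Theorem 5.6]{KM}. For a quasi-smooth stack with a finite $\Theta$-stratification, it expresses $\chi(F)$ as its value on the semistable locus plus one term for each stratum. That term is the Euler characteristic of $F/\Lambda(N)$ on the centre of the stratum. Here $N$ is the virtual normal bundle, $\Lambda(N)=\Lambda_{-1}N^*$, and the fraction is expanded in the destabilising direction.

Two cases follow at once from \eqref{zero}, because every centre has a spare determinant. Firstly, $\chi(\fP_\alpha,F)$ does not depend on $\nu>\mu(K\otimes L^{-1})$. Secondly, when all the ranks are $1$, $\chi(\fM_\alpha,F)$ does not depend on $\sigma$. So in rank one we may take $\nu$ or $\sigma$ large. Then all the maps are nonzero, and we have a nested Hilbert scheme.

Let $\Res_w$ denote the difference of the constant terms of the expansions at $w=0$ and $w=\infty$. By a tautological class we mean a polynomial in push downs of tensor constructions on the universal sheaves and classes from $S$.

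\begin{prop}\label{rec}
Let all the ranks of $\alpha$ be $a\ge2$, and let $L$ have large degree. Let $F$ be a Laurent polynomial in $w$ with tautological coefficients. Then
\[
\Res_w\chi\bigg(\fM_\alpha,\frac F{\Lambda(R\Gamma(E_0\otimes L)\,w^{-1})}\bigg)\ =\ \pm\!\!\sum_{\alpha'+\alpha''=\alpha}\!\!\Res_w\chi\bigg(\fP_{\alpha'}\times\fM_{\alpha''},\frac F{\Lambda(N)}\bigg),
\]
where all the ranks of $\alpha'$ are $1$, the framed summand has weight $w$, and the sign is universal.
\end{prop}

\begin{proof}
Consider framed chains of type $\alpha$ with fixed determinant. There are none for $\nu<\mu(\alpha)$. There are none for $\nu\gg0$ either, since $s$ generates a proper subchain whose saturation has degree bounded below.

On a wall, each stratum for either chamber has centre $\fP_{\alpha'}\times\fM_{\alpha''}$ with $\mu(\alpha'')=\nu$. The two chambers give the two expansions, so the residues over all the walls sum to zero.

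By Lemma \ref{van} we need only consider $\alpha'$ with $l$ ranks equal to $1$ and the rest zero. If $0<l<k$ the same Lemma applies to $\alpha''$. The term $l=0$ is the left hand side. For $l=k$ we get those $\alpha'$ with $\mu(\alpha')<\mu(\alpha)$. When $L$ has large degree this includes all the $\alpha'$ that contribute, by \eqref{GT} below.
\end{proof}

\section{Reduction to nested Hilbert schemes}
Consider a nested Hilbert scheme of rank one sheaves $I_0(-\beta_1)\subset I_1$, $I_1(-\beta_2)\subset I_2$, and so on. By \cite{GT1} and \cite[Theorem 5.6]{GT2} its virtual cycle pushes forward, in the product of the Hilbert schemes of points and the linear systems, to
\begin{equation}\label{GT}
\prod_j\SW(\beta_j)\ c_{n_{j-1}+n_j}\big(R\Gamma(\beta_j)-R\Hom(I_{j-1},I_j(\beta_j))\big)\times[\mathrm{pt}].
\end{equation}
The higher Chern classes of these complexes vanish \cite[Theorem 3]{GT1}. There are finitely many basic classes. They satisfy $\beta^2=\beta\cdot K$ and $\SW(K-\beta)=(-1)^\chi\SW(\beta)$.

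Now apply Proposition \ref{rec} $a-1$ times, with variables $w_1,\ldots,w_{a-1}$, to
\begin{equation}\label{many}
F\cdot\prod_{i<i'}(1-w_{i'}/w_i)^{M}\Big/\prod_i\Lambda\big(R\Gamma(E_0\otimes L)\,w_i^{-1}\big).
\end{equation}
On the summand split off at step $i$, the later denominators have poles at $w_{i'}=w_i$. Their order is bounded in terms of the basic classes, so the numerator cancels them for a fixed large $M$. Thus the Proposition applies at every step.

We end with $a$ chains of rank one, which we call \emph{columns}. The first $a-1$ of them are framed. Each residue is at the only remaining pole, where the weight of a column equals that of the last one. So by virtual Riemann-Roch and \eqref{GT}, the result depends on only finitely many components of $\ch F$.

If $F$ is independent of the $w_i$ and $\chi(E_0\otimes L)$ is large, the left hand side is $\pm\chi(\fM_\alpha,F)$. There is therefore a linear functional $\int_\alpha$ on tautological cohomology classes, vanishing in high degree, such that
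\[
\chi(\fM_\alpha,F)\ =\ \int_\alpha\ch(F)\operatorname{td}(T^{\mathrm{vir}})
\]
for $F$ of weight zero. It does not depend on $L$. When there are no strictly semistable chains it is the integral over the virtual cycle.

The Todd class in \eqref{many} is the same tautological class on both sides, so we may absorb it into $F$. The identity then holds in cohomology, with Euler classes in place of $\Lambda$ and additive variables $w_i$.

\subsection*{Generating series}
Twist the universal chain formally so that $c_1(E_0|_{\mathrm{pt}})=0$. Let $p_n=n!\ch_n(E_0|_{\mathrm{pt}})$ for $n\ge2$. On the fixed loci, the rank one sheaf in column $i$ and \emph{row} $j$ now has weight
\begin{equation}\label{A}
A_{ij}\ =\ w_i-jm,\qquad\text{where }\ w_a:=-\sum_{i<a}w_i.
\end{equation}
We regard $m$ as a nonzero number, and put
\[
g(x)\ =\ y\prod_{i<a}(1-x/w_i)\ =\ y_0+y_1x+\cdots+y_{a-1}x^{a-1}.
\]
Let $\cR$ be the ring of Laurent series in $q$ whose coefficient of $q^n$ lies in $\C[\![p_2,p_3,\ldots]\!][y_0,\ldots,y_{a-1}]$ and has degree $O(n)$ in the $y_i$. Fix $c_1$, and for $P\in\cR$ define
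\[
\I(P)\ =\ \sum_\alpha(-1)^{\vd}\,q^{\Delta-r\chi/2+rK^2/24}\int_\alpha\frac{P|_{g=1}}{e(N^{\mathrm{vir}})}\,.
\]
The sum is over all types with $k$ ranks equal to $a$ and first Chern class $c_1$, and $N^{\mathrm{vir}}$ is the Vafa-Witten normal bundle. Our aim is to compute $\I(1)$.

Let $G(P)$ be the corresponding sum of integrals over products of Hilbert schemes, before taking residues. That is, we insert $P$ and the normalised framing factor $g(-R\Gamma(E_0\otimes L))$, divide by the Euler classes of the remaining moving parts, and replace the fixed part by \eqref{GT}. It lies in a field $\F$ of iterated Laurent series, first in the $w_i$ and then in $q$. We write $G=G(1)$.

We compare two such set-ups with the same $a$. The second, marked by a prime, will have chains of length one, with $(q,m)$ replaced by $(q^k,km)$.

\begin{prop}\label{transfer}
Let $L=L_n$ and $L'=L'_n$ have large degree, with $\chi(L_n)$ and $\chi(E'_0\otimes L'_n)$ growing like $n^2$. Let $P_n,P'_n$ be polynomials of degree $O(n)$ in finitely many fixed elements of $\cR$. If $G(P_n)=G'(P'_n)$, then
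\[
\I(P_n)-\I'(P'_n)\ =\ O\big(q^{\varepsilon n^2}\big)
\]
for some $\varepsilon>0$. In particular, if $G(P)=0$ for all $n$ then $\I(P)=0$.
\end{prop}

\begin{proof}
Multiply $G(P)$ by $\prod_{i<i'}(1-w_{i'}/w_i)^M\prod dw_i/w_i$ and take the iterated residue. This operation is the same in both set-ups.

Consider a type $\alpha$ and a monomial of degree $d$ in the $y_i$. It contributes to the power $y^{d-\chi(E_0\otimes L)}$. If this exponent is below a fixed constant, then the numerator is a polynomial in the $w_i$, and the cohomological form of \eqref{many} applies. On $\fM_\alpha$ the framing factor is $y^{-\chi(E_0\otimes L)}(1+O(1/w))$. So the residue just sets $1/w_i=0$, and we get the corresponding term of $\I(P)$.

It remains to bound the other terms of $\I(P)$. If $\int_\alpha\ne0$, then by \eqref{GT} the $c_1(E_j)$ lie in a finite set. The discriminants of the $E_j$ are bounded below, by semistability and Bogomolov's inequality. Hence $\chi(E_0\otimes L)\ge\varepsilon'n^2-\Delta$. Since $d$ grows at most linearly in $n$ and the power of $q$, the other terms have order at least $\varepsilon n^2$.
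\end{proof}

\section{The blow up function}\label{blow}
Let $M(r,n)$ be the moduli space of framed sheaves $\cE$ on $\mathbb P^2$, with torus weights $\varepsilon_1,\varepsilon_2$ and $A_1,\ldots,A_r$. Let $\mathcal V=H^1(\cE(-1))$. For a polynomial $g$, form the Nekrasov function
\[
\mathsf Z\ =\ \sum_nq^n\int_{M(r,n)}e(T\otimes\ft^{-1})\,g(\mathcal V).
\]
Let $\langle\,\cdot\,\rangle$ denote the normalised expectation of a characteristic class of $\cE$ at the origin, in the limit $\varepsilon_1,\varepsilon_2\to0$. It is multiplicative.

Define $\widehat{\mathsf Z}_\ell$ in the same way on the blow up, with $c_1=\ell C$ and weight $q^{\Delta-r/24}$, and with the extra insertion $\exp\big(t\,f(\cE)/[C]\big)$. Here $f$ is a polynomial, which we \emph{sum} over the Chern roots. Localisation \cite{NY1} gives
\begin{equation}\label{B}
B_\ell(t)\ :=\ \lim_{\varepsilon\to0}\frac{\widehat{\mathsf Z}_\ell}{\mathsf Z}\ =\ e^{h_2t^2}\sum_{\bk\in\Z^r,\ \sum k_\nu=\ell}\fc(\bk)\,e^{h(\bk)t}.
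\end{equation}
The function $\log\fc$ is quadratic in $\bk$, and $h$ is affine with slopes $-\partial\langle f\rangle/\partial A_\nu$.

Each power of $q$ involves only a finite jet of $g$ and $f$ at the $A_\nu$, and has poles only along $A_\nu=A_{\nu'}$. So we may use germs of functions. We specialise to \eqref{A}. We take $g$ as before near $0$, and $g=1$ near $-jm$ for $j>0$. For $f$ we take an arbitrary germ at each $-jm$.

Then $\fc(\bk)$ has a factor of weight zero, and so vanishes, unless all the $r-1$ \emph{jumps}
\[
\beta_{i0}=k_{i0}\quad(i<a),\qquad\beta_{ij}=k_{ij}-k_{i,j-1}+1\quad(j>0)
\]
are $0$ or $1$. Let $\ell_j=\sum_ik_{ij}$ be the degree of row $j$. In the coordinates $(\beta,\ell_0)$, the function $\fc$ is a product of elements of $\F^*$ raised to the powers
\[
1,\quad\beta_\nu,\quad\beta_\nu\beta_{\nu'},\quad\ell_0,\quad\ell_0\beta_\nu,\quad\tfrac12(\ell_0^2-\ell_0).
\]
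Given basic classes $\beta_\nu$ and $c\in H^2(S,\Z)$, define $\fc[\beta,c]$ by replacing these powers with
\[
-K^2,\quad-\beta_\nu K,\quad-\beta_\nu\beta_{\nu'},\quad-cK,\quad-c\beta_\nu,\quad-\tfrac12(c^2-cK).
\]
This is compatible with integral affine changes of coordinates, if we read the constant $1$ as $K$. Let $\ev\colon\cR\to\F$ be the homomorphism taking $p_n$ to its expectation in row $0$.

\begin{lem}\label{mult}
There is an $\mathsf A\in\F^*$, independent of $S$, such that
\[
G(P)\ =\ \ev(P)\,\mathsf A^\chi\ \Xi,\qquad\Xi\ :=\ \sum_\beta\prod_\nu\SW(\beta_\nu)\ \fc[\beta,c].
\]
Here $c=c_1(E_0\otimes L)$ is determined by $c_1$ and $\beta$; if it is not integral, we omit the term.
\end{lem}

\begin{proof}
Start with arbitrary weights and line bundles. By \cite{EGL}, the series of Hilbert scheme integrals is a product of universal series raised to $\chi$ and to the intersection numbers. On a toric surface it is a product of copies of $\mathsf Z$, one for each fixed point. This shows that point classes factor out as $\ev(P)$. Blowing up leaves $\chi$ unchanged, and identifies the other series with the factors of $\fc$. The terms with no points are powers of the weights, with exponents given by Riemann-Roch, so they have the same form.

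By the vanishing of higher Chern classes after \eqref{GT}, the Euler classes in the numerator are polynomial in the weights. At \eqref{A} they specialise to the classes in \eqref{GT}.
\end{proof}

\begin{lem}\label{K3}
We have $\mathsf A=\mathsf A'/k$ and $\ev=\ev'$. The second differences in $\ell_0$ of $\fc$ and $\fc'$ agree. All rows have the same expectations, up to the shift by $jm$. The slope of $h$ along a framing jump $\beta_{i0}$ agrees with that of $h'$, when $f'$ is the sum of the germs of $f$.
\end{lem}

\begin{proof}
Take $K=0$, trivial jumps between the rows, and arbitrary weights and classes for the columns. On a K3 surface the Chern class in \eqref{GT} is the diagonal if $n_{j-1}=n_j$, and zero otherwise \cite{CO}. So all the $E_j$ equal $E_0$. The virtual tangent bundle is then $R\Hom(E_0,E_0)$ times
\[
(\ft-1)\sum_{j,j'}\ft^{j-j'}\ =\ (\ft^k-1)+\sum_{j=1}^{k-1}(\ft^j-\ft^{-j}).
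\]
The first term is the primed theory. By Serre duality the rest contributes the sign $(-1)^{(k-1)\chi(E_0,E_0)}$, which is the ratio of the two signs $(-1)^{\vd}$. Removing the trace gives $m^\chi$ in place of $(km)^\chi$.

This proves everything except that it only determines $\mathsf A^2$. The same computation of the terms with no points is valid for any $\chi$, and fixes the sign.
\end{proof}

Let $B_{\bl}$ be the part of \eqref{B} with given row degrees $\bl=(\ell_0,\ldots,\ell_{k-1})$.

\begin{prop}\label{poly}
Each Taylor coefficient of $B_{\bl}(t)$ is $\ev(P)$ for some $P\in\cR$. Its value at $g=1$ is the corresponding coefficient for the theory with $g=1$.
\end{prop}

\begin{proof}
By \cite[Theorem 2.6]{NY}, an integral on the blow up is an integral on $M(r,n)$ with an extra insertion. That insertion is a series in $q$, $t$, $1/m$ and $g-1$ whose coefficients are polynomial in the $c_i(\cE|_0)$ and the $\varepsilon_i$. The proof only uses that modifying $\cE$ along $C$ multiplies the integrand by a series in the Chern classes of $\cE$ along $C$. So it allows our factor $e(T\otimes\ft^{-1})$; see \cite{KT,KLT} for this extension.

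Define $\hat A_\nu=A_\nu+O(q)$ by $\langle c(\cE|_0)\rangle=\prod(1+\hat A_\nu)$. In these variables a coefficient of $B_\ell$ is polynomial in $m$ and the jets of $g$ and $f$, with poles only on the diagonals. By the previous paragraph these poles cancel. This holds for all polynomials $g$ and $f$. By interpolation it holds for germs, up to denominators $\hat A_\nu-\hat A_{\nu'}$ between different rows, and these are units.

So the coefficient is a power series in the symmetric functions of each row, and hence in the $p_n$, by Lemma \ref{K3}. Its degree in the $y_i$ is bounded by the rank of $\mathcal V$. Finally, adding $s_jx$ to the germ of $f$ at $-jm$ multiplies $B_{\bl}$ by $e^{-ts_j\ell_j}$, which separates the row degrees.
\end{proof}

\section{Vacua}
Put
\[
Y(x)=x^a\exp\Big(\!-\sum_{n\ge2}\frac{p_n}{nx^n}\Big),\qquad U(x)=Y(x+km)\,Y(x-km),
\]
expanding $U$ in positive powers of $x$. For each $\Lambda'$, let $\fv_b$ be the point at which $g=1$ and
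\[
p_n\ =\ \int_{v_0}^{v_0+a}x(v)^n\,dv,\qquad x(v)=rm\,\zeta(v)+\mathrm{const}.
\]
Here $\operatorname{Im}v_0=\frac12\operatorname{Im}a\tau'$, and the constant makes $p_1=0$. The $p_n$ are series in $Q=\ee(\tau')$ of positive order, so $P(\fv_b)$ makes sense for $P\in\cR$. The leading term of $p_2$ is a nonzero multiple of $Q$, so these $a$ points are distinct.

\begin{prop}\label{vac}
There are Laurent series $\mathsf w_b$ such that $\I(P)=\sum_{b=0}^{a-1}\mathsf w_b\,P(\fv_b)$ for all $P\in\cR$. The same holds for $\I'$.
\end{prop}

\begin{proof}
We find relations in the kernel of $\ev$. By Proposition \ref{transfer}, $\I$ and $\I'$ kill the ideal they generate. By Lemma \ref{K3} we may work in the primed theory.

The poles of $\langle Y\rangle$ at removable boxes cancel those of $q^k\langle gU/Y\rangle$ at addable boxes \cite{Ne}. So after applying $\ev$,
\begin{equation}\label{loop}
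X\ :=\ Y+q^kgU/Y\qquad\text{has no negative powers of }x.
\end{equation}
These relations express the $p_n$ in terms of $p_2,\ldots,p_a$.

Since $g(w_i)=0$, column $i<a$ contains no boxes. Thus $Y$ is regular near $w_i$, with a simple zero there. So $X^2-4q^kgU=(Y-q^kgU/Y)^2$ is a square near each of these $a-1$ points. Its Weierstrass polynomial $W$, of degree $2a$, therefore satisfies the equations of the closed locus
\begin{equation}\label{sq}
W\ =\ (\text{polynomial of degree }a-1)^2\cdot(\text{quadratic}).
\end{equation}

Now set $g=1$ and invert $q$. The points of the quotient ring are solutions in which the $p_n$ are Puiseux series of positive order. We claim the small roots of $X$ have order at least $k/2a$.

If not, then since $p_1=0$ they form at least two clusters, each in a disc on whose boundary $|X|^2>|q^k|$. On such a disc $X^2-4q^kU$ is not a square. (Otherwise $X\pm\sqrt{X^2-4q^kU}$ would be units, of absolute value $|q|^{k/2}$ at a root of $X$ and hence everywhere.) So each disc contains two roots of odd multiplicity, contradicting \eqref{sq}.

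Rescale $x$ by $q^{k/2a}$. To leading order, \eqref{sq} becomes Pell's equation for $X$. Its solutions are the $a$ rescaled Chebyshev polynomials. They are reduced, because the critical values of such a polynomial are local coordinates. By Hensel's lemma the quotient ring is therefore reduced, with at most $a$ points.

It remains to see that the $\fv_b$ are solutions. At $\fv_b$ we have $\log Y(x)=\int\log(x-x(v))\,dv$. Since $x(v+a\tau')=x(v)-km$, the residue theorem on a fundamental annulus gives
\begin{equation}\label{Yv}
Y(x)/Y(x-km)\ =\ \ee(v)\qquad\text{when }x=x(v),
\end{equation}
for $v$ on one side of the contour. For the point $v^*$ on the other side with $x(v^*)=x$, it gives $Y(x+km)/Y(x)=q^{-k}\ee(v^*)$. Thus
\[
Y\pm q^kU/Y\ =\ Y(x-km)\big(\ee(v)\pm\ee(v^*)\big).
\]
Near $x=0$ the map $x(v)$ is a double cover with two branch points. This gives \eqref{loop} and \eqref{sq}.
\end{proof}

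\section{Singular spectral curves}\label{curves}
In this Section $g=1$. For a monic polynomial $T$ of degree $r$, let $\Sigma_T$ be the curve
\[
\sum_{n\in\Z+\frac12}(-1)^{n-\frac12}q^{n^2/2}\,\ee(nv)\,T(x-nm)\ =\ 0,
\]
modulo $(v,x)\sim(v+1,x)\sim(v+\tau,x-m)$. We complete it by the smooth point $\infty$ where $v=0$ and $x$ has its only pole. It is an $r$-fold cover $\pi\colon\Sigma_T\to\C/\Lambda$ of arithmetic genus $r$. These are the Calogero-Moser spectral curves \cite{DW,DP}. We use two known results.

\begin{thm}[Nekrasov-Okounkov {\cite[\S6]{NO}}]\label{NO}
For general $A_\nu$ and small $q$, let $\mathsf Y(x)$ be the expectation of $e(\cE^*|_0\otimes e^x)$. Then $\ee(v)=\mathsf Y(x+\frac m2)/\mathsf Y(x-\frac m2)$ is the branch at $\infty$ of a curve $\Sigma_T$. The $\partial_{A_\nu}v\,dx$ are, up to sign, its normalised holomorphic differentials. Its period matrix $\Omega$ is the Hessian of the prepotential, so the quadratic part of $\fc(\bk)\,q^{\ell^2/2r}$ is $\ee(\frac12\bk^T\Omega\,\bk)$.
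\end{thm}

\begin{thm}[Kuhn-Leigh-Tanaka {\cite[Theorem 1.4]{KLT}}]\label{KLT}
$B_\ell(0)=\Theta_\ell/\eta^r$.
\end{thm}

(The second is the cohomological limit of their formula for $\chi_y$-genera.) Form the series
\[
\mathbf B(z,t)\ =\ \sum_{\ell\in\Z}B_\ell(t)\,(-1)^\ell q^{(\ell+r/2)^2/2r}\,\ee\big((\ell+\tfrac r2)z\big),
\]
so that $\mathbf B(z,0)=\theta(z|\tau)^r/\eta^r$. Expanding $v$ at $\infty$ identifies the coefficients of $T$ with the expectations of the Chern classes of $\cE$, by a triangular substitution. So Proposition \ref{poly} makes $\mathbf B$ a function of $T$.

Let $P_z$ be the line bundle on $\C/\Lambda$ with multiplier $\ee(z)$ along $\tau$. Choose $\tilde f$ with $\tilde f(x+\frac m2)-\tilde f(x-\frac m2)=-f'(x)$. Let $\mathbf T(z,t)$ be the theta function of $\Sigma_T$, evaluated at the line bundle $\cO((r-1)\infty)\otimes\pi^*P_z$ reglued at $\infty$ by $e^{t\tilde f}$. It is defined up to the exponential of a quadratic in $(z,t)$. As a Segal-Wilson tau function \cite{SW} it depends holomorphically on $T$, even where $\Sigma_T$ is singular.

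\begin{prop}\label{tau}
For all $T$, the functions $\mathbf B$ and $\mathbf T$ agree up to the exponential of a quadratic.
\end{prop}

\begin{proof}
First let $T$ be as in Theorem \ref{NO}. Riemann's series writes $\mathbf T$ in the form \eqref{B}, with the same slopes of $h$. Its coefficients $\tilde\fc$ have the same quadratic part as $\fc$. We must match the linear and constant parts.

The sections $1,x,\ldots,x^{r-1}$ identify $\pi_*\cO((r-1)\infty)$ with the indecomposable unipotent bundle of rank $r$ \cite{TV}. So $\mathbf T(z,0)$ vanishes to order $r$ at $z=0$, and nowhere else on $\C/\Lambda$. We can thus normalise $\tilde\fc$ to satisfy Theorem \ref{KLT}. Both $\fc$ and $\tilde\fc$ are then invariant under adding $(1,\ldots,1)$ to $\bk$.

At $q=0$ the curve is a line with $A_\nu\pm\frac m2$ glued. Its theta function is a sum of Vandermonde determinants in the points $x_\nu=A_\nu+m(k_\nu-\frac12)$, for $k_\nu\in\{0,1\}$, with exponents $\sum\tilde f(x_\nu)$. So the leading coefficient of $\tilde\fc(1_D)$ is
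\[
c_D\ =\ \prod_{\nu\in D,\ \nu'\notin D}\frac{A_\nu-A_{\nu'}+m}{A_\nu-A_{\nu'}}\,.
\]
Localisation on the blow up gives the same for $\fc$.

Therefore $\fc/\tilde\fc=s_0\prod s_\nu^{k_\nu}$ with all $s_\nu=1+O(q)$. Let $\dot s_\nu$ be the coefficients of the lowest power of $q$ at which some $s_\nu\ne1$. Theorem \ref{KLT} gives $\dot s_0=0$ and
\[
\sum_{|D|=\ell}c_D\sum_{\nu\in D}\dot s_\nu\ =\ 0,\qquad\ell=1,\ldots,r.
\]
When $A_{\nu+1}=A_\nu-m$ only the initial segments $D$ survive, and this system is triangular. So it is nondegenerate for general $A$, and $\fc=\tilde\fc$.

Each Taylor coefficient of $B_\ell$ is polynomial in $T$, by homogeneity. We have just seen that it converges on an open set of $T$, so it converges for all $T$. The identity now follows by analytic continuation.
\end{proof}

The map $v\mapsto(v,\,rm\,\zeta(v)+\mathrm{const})$ takes $\C/\Lambda'$ onto one of these curves. By \eqref{Yv} it is the curve of the point $\fv_b$, once we give all $k$ rows the same expectations. It glues $v_\lambda$ to $v_\lambda+\lambda$, by \eqref{node}.

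\begin{lem}
For small $q$ these $r-1$ pairs are disjoint, and are the nodes of the curve. The only exception is when $a,k,b$ are all even. Then three pairs make up an ordinary triple point at the half periods.
\end{lem}

\begin{proof}
In the coordinate $u=\ee(v/a)$,
\[
a\zeta\ =\ \frac{u+1}{2(u-1)}+\sum_{n\ge1}\Big(\frac{Q^n/u}{1-Q^n/u}-\frac{Q^nu}{1-Q^nu}\Big).
\]
For $j>0$, the implicit function theorem gives our solution $u\to-j/(k-j)$. Its partner has size $|Q|^{j/k}$. For $j=0$ the two points $u',u''$ have size $|Q|^{1/2}$, and
\[
u'u''\ =\ -Q\big(1-2(u'+u'')+\cdots\big).
\]
Comparing sizes, two pairs can only meet if such a pair $u',u''$ meets one with $j=k/2$. The remaining point is then $u=-1+(u'+u'')+\cdots$, where $a\zeta=-\frac14(u'+u'')+\cdots$. But \eqref{node} requires $a\zeta=-(u'+u'')+\cdots$ there.

So $u''=-u'$. The three points are then the half periods, and $\frac12\Lambda'\subset\Lambda$. The three branches have distinct slopes, since $\wp$ separates the half periods. In both cases we have accounted for the whole drop in genus from $r$ to $1$.
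\end{proof}

On a singular curve, $\mathbf T$ is the determinant of the gluing conditions on the sections over the normalisation \cite{Mu,SW}. Here there are $r-1$ sections. At $t=0$, Frobenius' formula for their determinant gives $\sum_IF_I(z)$, where
\begin{equation}\label{FI}
F_I(z)\ =\ (-1)^{|I|}\,V_I\ \ee\big(\!-(\delta_I+\tfrac{\epsilon k}2)z\big)\ \theta\Big(\tfrac1a\textstyle\sum_\lambda v^I_\lambda-kz\,\Big|\,\tau'\Big).
\end{equation}
The involution $v\mapsto-v$ pairs off the $v_\lambda$, apart from those at half periods. So modulo $a$, the sum $\sum v_\lambda$ is $a\tau'/2$ if $a$ is even, $a/2$ if $a$ is odd and $k$ is even, and $0$ if $r$ is odd. Expand $\theta$, writing its summation index as $n+\frac12=-d-\frac{a+\epsilon}2$, and put $\ell=kd-\delta_I$. Up to a factor independent of $I$ and $z$, we get
\begin{equation}\label{expand}
F_I(z)\ =\ u_I\sum_\ell\varphi_I(\ell)\,(-1)^\ell q^{(\ell+r/2)^2/2r}\,\ee\big((\ell+\tfrac r2)z\big).
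\end{equation}

\begin{prop}\label{data}
Let $f$ be very general. At $\fv_b$, the formula \eqref{B} holds with the $\bk$ replaced by pairs $(I,d)$, with $\ell=kd-\delta_I$, and with coefficients $\gamma_I\,\varphi_I(\ell)$. Moreover:
\begin{enumerate}
\item $h$ is affine in $(1_I,d)$, and no two of its $r$ slopes are proportional over $\Q$.
\item The nodes with $j>0$ give the jumps into row $k-j$. Such a jump is $1$ when $\lambda\notin I$. The nodes with $j=0$ give the framing jumps, with the same slopes as in the primed theory.
\item The exponents are distinct, except at a triple point. There the $I$ which choose three different half periods collide in pairs. Each such pair contributes $e^{ht}$ times a polynomial of degree exactly $1$, and has $\gamma_I^{-1}=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Use Proposition \ref{tau}. Periodicity in $z$ removes the quadratic terms involving $z$. Theorem \ref{KLT} fixes the normalisation to be \eqref{gamma}.

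Turning on $t$ multiplies each term of \eqref{expand} by $e^{ht}$. Here $h$ is a constant plus the integral of $\tilde f\omega/2\pi\sqrt{-1}$ around a large circle in the $x$-plane. The differential $\omega$ has residue $1$ at $v_\lambda+\lambda$ and $-1$ at $v_\lambda$, for each $\lambda\in I$, and has an integral period given by $d$. The sign is the one we found at $q=0$. This extends to germs $f$, by $q$-adic approximation.

The $r$ differentials giving the slopes are independent for a nodal curve. At a triple point there is a single relation, among three of them. This proves (1).

For $j>0$ the point $v_\lambda$ lies near $x=-(k-j-\frac12)m$. Take $\tilde f$ to be $1$ near this point, and $0$ near the other half integer multiples of $m$. Then $h$ is $\ell_{k-j}-\ell_{k-j-1}$ plus a constant. By the residue theorem it also counts the $v_\lambda$ with this $j$ that are chosen by $I$. The nodes with $j=0$, and their differentials, are the same for the primed curve. This proves (2).

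At a triple point, moving one branch gives a triangle of nodes. Its gluing conditions converge to those of the triple point, and the determinant vanishes to first order. So do the $V_I$ which choose the same half period twice. The remaining $V_I$ do not vanish, and come in pairs. The exponents in a pair differ at first order by the integral of $\tilde f$ against a nonzero differential with double poles. This proves (3).
\end{proof}

\section{Comparison with an elliptic surface}
Let $S'$ be a simply connected elliptic surface with a section $\sigma_0$, irreducible fibres $\mathsf f$, and the same $\chi$ as $S$. We take $c_1'=\sigma_0+l\mathsf f$ for some $l\in\Z$. The basic classes are the $j\mathsf f$, with $\SW=(-1)^j\binom{\chi-2}j$. So Proposition \ref{data} gives
\begin{equation}\label{ref}
\Xi'(\fv_b)\ =\ \ee\Big(\frac{b(a-1)c_1'^2}{2a}\Big)\prod_{i=1}^{a-1}\big(1-\ee(i/a)\big)^{\chi-2}\ =\ a^{\chi-2}\,\ee\Big(\frac{b(a-1)c_1'^2}{2a}\Big).
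\end{equation}
Here, and for $\Xi(\fv_b)$, we substitute the coefficients of Proposition \ref{data} for $\fc$.

\begin{prop}\label{compare}
$\mathsf w_b\ =\ k^{-\chi}\,\Xi(\fv_b)\,\mathsf w'_b\big/\Xi'(\fv_b)$.
\end{prop}

\begin{proof}
If some element of $\ker(\ev)$ is nonzero at $\fv_b$, then both weights vanish. So we may assume that $\fv_b$ defines a local ring $O$ of the domain $\ev(\cR)$. Let $O^h$ be its strict henselisation.

Take $L_n$ to be $n$ times the pull back of an ample class on the minimal model of $S$, with $n$ even. Take $L'_n=\frac12aL_n^2\,\mathsf f$. By Lemmas \ref{mult} and \ref{K3},
\[
R_n\ :=\ G/G'\ =\ k^{-\chi}\,\Xi/\Xi',
\]
and the terms with exponents quadratic in $n$ cancel. We will show that $R_n$ lies in $O$, with the expected value.

Each exceptional curve of $S$ multiplies $\Xi$ by some $B_\ell(0)$. This lies in $O$, and has value $\Theta_\ell/\eta^r$. So from now on we may assume $S$ is minimal.

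Consider the box of those $\bk$ with all jumps in $\{0,1\}$ and $\ell_0\in\{0,1,2\}$. The functions $B_{\bl}$ for this box have their Taylor coefficients in $O$, by Proposition \ref{poly}.

\smallskip\noindent\textbf{Claim 1.} \emph{The coefficient $h_2$ lies in $O$. For each $\bl$, so do the coefficients of the polynomials $D$ and $N$ defined by}
\[
D(X)=\prod_\bk\big(X-h(\bk)\big),\qquad\frac{N(X)}{D(X)}=\sum_\bk\frac{\fc(\bk)}{X-h(\bk)}\,.
\]
\emph{Their resultant is a unit.}

Choose $\bl$ so that all the jumps between rows are $0$. Its $2^{a-1}$ exponents stay distinct at $\fv_b$. The operator $\prod(\partial_t-2h_2t-h(\bk))$ kills $B_{\bl}$. At $\fv_b$ no nonzero operator of lower order with polynomial coefficients does so, because distinct exponentials are independent over rational functions. So its coefficients solve a linear system over $O$ which has full rank at $\fv_b$. By Cramer's rule they lie in $O$, and hence so does $h_2$.

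Now $e^{-h_2t^2}B_{\bl}$ satisfies the constant coefficient equation $D(\partial_t)$, for any $\bl$. By Proposition \ref{data} it satisfies none of lower order at $\fv_b$. So its Hankel determinant is a unit, which gives the rest of Claim 1.

\smallskip\noindent\textbf{Claim 2.} \emph{$R_n$ lies in the fraction field of $O$.}

The points $(\bl,h(\bk))$ have as convex hull a zonotope over $\Q$. Its $r$ generators are pairwise nonparallel, since this is true at $\fv_b$. So the set of points determines the generators up to sign and order. An automorphism over $O$ preserves this set, by Claim 1, so it acts by a symmetry of the box preserving the row degrees.

Such a symmetry permutes the jumps into each row, and permutes and reflects the framing jumps. Permutations do not change $\Xi$. A reflection replaces some $\beta_\nu$ by $K-\beta_\nu$, which multiplies $\Xi$ by $(-1)^\chi$. By Lemma \ref{K3} the same reflections occur for $\Xi'$. So $R_n$ is invariant.

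\smallskip\noindent\textbf{Claim 3.} \emph{$R_n$ lies in $O$, and its value at $\fv_b$ is $k^{-\chi}\,\Xi(\fv_b)/\Xi'(\fv_b)$.}

On each branch of $O^h$, the zonotope reduces to that of Proposition \ref{data}. So after a symmetry of the box we may label the exponents compatibly with that Proposition. The simple roots of the polynomials $D$ lift uniquely to $O^h$. They affinely generate all the others, even at a triple point. So all the $h(\bk)$ lie in $O^h$, and so do the
\[
\fc(\bk)^{-1}\ =\ D'(h(\bk))\big/N(h(\bk)).
\]
These are units at the simple roots, and vanish at the double ones.

The factors of $\fc$ with exponents $\ell_0$, $\ell_0\beta_\nu$ and $\frac12(\ell_0^2-\ell_0)$ are ratios of coefficients at simple roots, so they are units. If $S$ is not of general type, no other factor appears in $\Xi$. If it is, each term also contains one factor $\fc(\bk)^{-K^2}$, and $K^2>0$. So $\Xi\in O^h$. Likewise $\Xi'$ is a unit, by \eqref{ref}. Claim 3 now follows from Claim 2 and faithful flatness.

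\smallskip
As a function of $n$, $R_n$ is a finite sum of exponentials. Their bases lie in $O^h$ and are permuted by the symmetries. So $R_n$ satisfies a linear recurrence over $O$, and is a polynomial of degree $O(n)$ in finitely many elements of $O$.

Clearing denominators gives $G(P_n)=G'(P'_n)$, where $P_n$ is an $O(n)$th power of a fixed element which is nonzero at $\fv_b$. Multiply both by a polynomial in $p_2$ which vanishes at the other vacua but not at $\fv_b$. Propositions \ref{transfer} and \ref{vac} give
\[
\mathsf w_b-R_n(\fv_b)\,\mathsf w'_b\ =\ O\big(q^{\varepsilon n^2-O(n)}\big).
\]
But $R_n(\fv_b)$ does not depend on $n$, because $\Phi$ is periodic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
We first compute $\I'(1)$. Polarise $S'$ close to the fibre class. By \cite[Theorem 1.1]{Br} the moduli space is then smooth, projective and birational to $S'^{[n]}$, where $2n$ is its dimension. Both have nef canonical bundle. For the moduli space, this is because it is a nonnegative multiple of the determinant bundle of a fibre \cite[\S8.3]{HL}, and our sheaves are stable on the general fibre. So they have the same Betti numbers \cite{Wa}.

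The discriminant is congruent to $-(a-1)c_1'^2/2a$ modulo $1$. Projecting G\"ottsche's series $\eta^{-12\chi}$ to these powers gives
\[
\I'(1)\ =\ \frac1a\sum_{b=0}^{a-1}\ee\Big(\frac{b(a-1)c_1'^2}{2a}\Big)\,(-1)^{ab\chi}\,\eta(\tau')^{-12\chi}.
\]
Apply Proposition \ref{compare} to two primed set-ups. It shows that $\mathsf w'_b/\Xi'(\fv_b)$ does not depend on $l$. Since $c_1'^2=2l-\chi$, Fourier inversion in $l$ and \eqref{ref} give
\[
\mathsf w'_b\big/\Xi'(\fv_b)\ =\ a^{1-\chi}(-1)^{ab\chi}\,\eta(\tau')^{-12\chi}.
\]

Finally we use Proposition \ref{data} to write out $\Xi(\fv_b)$. For each of the $(k-1)a$ nodes with $j>0$ we replace the jump $\beta$ by $K-\beta$, at the cost of a sign $(-1)^\chi$. Then $\fc[\beta,c]$ becomes $\Gamma_\beta\,\Phi(c_1,\beta)$. So Proposition \ref{compare} gives $\mathsf w_b=Z^{a,k,b}_{c_1}$, and $\I(1)=\sum_b\mathsf w_b$.
\end{proof}

\section{S-duality}
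Mark objects at $\tau^*=-1/\tau$ with a star. Division by $\tau$ takes $\Lambda'$ to a sublattice $\Lambda'^*$ of $\Lambda^*$, and takes nodes to nodes. It may interchange the two branches $v_\lambda$ and $v_\lambda+\lambda$ of a node, in which case we say the node is \emph{flipped}. Let $\beta^*$ be obtained from $\beta$ by relabelling, and replacing $\beta_\lambda$ with $K-\beta_\lambda$ at the flipped nodes.

For a unimodular lattice of rank $\rho$, let
\[
\mathcal Ff(c)\ =\ r^{-\rho/2}\sum_{w\bmod r}\ee(-c\cdot w/r)\,f(w).
\]
By \eqref{expand}, the vector $\gamma_I\varphi_I$ gives the expansion of $\theta(z|\tau)^r\eta^{-r}F_I/\sum_JF_J$ in theta functions of level $r$. The last ratio is intrinsic to the curve and the choice of branches. So the transformation law of theta functions gives
\begin{equation}\label{rank1}
\gamma^*_{I^*}\,\varphi^*_{I^*}\ =\ \big(\tau/\sqrt{-1}\big)^{-1/2}\,\gamma_I\ \mathcal F\varphi_I.
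\end{equation}

\begin{lem}\label{gauss}
For any unimodular lattice, $\mathcal F\,\Phi(\cdot,\beta)=(a/a^*)^{\rho/2}\,\mathfrak d\ \Phi^*(\cdot,\beta^*)$. Here $\mathfrak d$ is the exponential of a fixed linear form in the intersection numbers of $K$ and the $\beta_\lambda$.
\end{lem}

\begin{proof}
Write $\doteq$ for equality up to such a factor, and $\Phi_0=\Phi(\cdot,0)$. Define the Heisenberg operators
\[
W(\iota+\delta\tau)f(c)\ =\ \ee\big((c+\delta/2)\cdot\iota/r\big)\,f(c+\delta).
\]
Directly from the definitions, $\Phi(\cdot,\beta)\doteq W(\sum\lambda\beta_\lambda)\Phi_0$. Also $W(\lambda'\beta)\Phi_0\doteq\Phi_0$ for $\lambda'\in\Lambda'$, and $\mathcal F\,W(X)=W(X/\tau)\,\mathcal F$. So it is enough to treat $\beta=0$.

For $\Z C$, the equation \eqref{rank1} gives
\[
\mathcal F\Phi_0\ =\ \varrho\,(a/a^*)^{1/2}\,W(YK)\,\Phi_0^*,
\]
where $|\varrho|=1$ and $Y$ is the sum of the flipped $\lambda^*$. Both $\Phi_0$ and $\Phi_0^*$ are even functions, so $W(2YK)\Phi_0^*=\Phi_0^*$. The same equation therefore holds for any odd multiple $K$ of $C$. Its complex conjugate is the equation for the lattice $\langle1\rangle$.

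Every unimodular lattice becomes diagonal after adding $\langle1\rangle\oplus\langle-1\rangle$. Taking tensor products, we get the equation in general, with constant $\varrho^{-\mathrm{signature}}$. For the $E_8$ lattice with $K=0$, both sides are positive at $c=0$, since this lattice is hyperbolic at every prime. So $\varrho^8=1$. As the signature is congruent to $K^2$ mod $8$, the constant is $\varrho^{-K^2}$.
\end{proof}

\begin{lem}\label{sign}
Let $\Pi=(-1)^{a(b+k-1)}a^{-6}\eta(\tau')^{12}$, and let $n$ be the number of flipped nodes. Then $\Pi^*=(-1)^{r+n}\,\tau^6\,\Pi$.
\end{lem}

\begin{proof}
The involution $v\mapsto-v$ pairs off the nodes with $2\lambda\notin\Lambda'$, and respects our choice of branches. So these are flipped in pairs.

Let $e_1,e_2,e_3$ be the values of $\wp_{\Lambda'}$ at $\frac a2$, $\frac{a+a\tau'}2$, $\frac{a\tau'}2$. Up to a universal constant, $a^{-6}\eta(\tau')^{12}=(e_1-e_2)(e_1-e_3)(e_2-e_3)$.

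If $r$ is odd, then $\Pi$ is this product with the half periods ordered like those of $\Lambda$. Passing to $\tau^*$ interchanges two of them, which gives the sign $-1$.

If $r$ is even, there are one or three nodes with $2\lambda\in\Lambda'$. For these put $\wp_0=\wp(v_\lambda)$ and $\wp_1=\wp(v_\lambda+\lambda)$. We have $\wp_0=e_3$ when $\lambda=a/2$, and $\wp_0=e_1$ otherwise. Substituting, with the same universal constant,
\[
\Pi=(\wp_1-\wp_0)\big(\wp(\lambda)-\wp_0\big)\big(\wp(\lambda)-\wp_1\big)\qquad\text{or}\qquad\Pi=\prod_{2\lambda\in\Lambda'}(\wp_1-\wp_0)
\]
respectively. Both expressions have weight $6$, and change sign under each flip.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Equation \eqref{node} asks for the zeros of an elliptic function, so the unordered set of nodes is defined for all $\tau$. Continuing around a loop permutes the nodes and flips an even number of them. This does not change \eqref{Z}, by the argument below with the identity in place of $\mathcal F$. So $Z_c$ is meromorphic.

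Let $S$ be minimal. If it is not of general type, then $\mathfrak d=1$ in Lemma \ref{gauss}. If it is, then $\mathfrak d$ for $\beta=1_IK$ is the $(-K^2)$th power of its value for $\Z C$. Combining this with \eqref{rank1}, and using $b_2+K^2=12\chi-2$, we find in both cases that
\[
\Gamma^*_{\beta^*}\,\Phi^*(\cdot,\beta^*)\ =\ \big(\tau/\sqrt{-1}\big)^{K^2/2}\,(a^*/a)^{6\chi-1}\ \Gamma_\beta\ \mathcal F\,\Phi(\cdot,\beta).
\]
The flips multiply $\prod\SW(\beta_\lambda)$ by $(-1)^{n\chi}$. The prefactor in \eqref{Z} is $a^{1-6\chi}(r\Pi)^{-\chi}$. So Lemma \ref{sign} gives
\[
Z^{a^*,k^*,b^*}(-1/\tau)\ =\ (-1)^{(r-1)\chi}\big(\tau/\sqrt{-1}\big)^{-6\chi+K^2/2}\ \mathcal FZ^{a,k,b}(\tau).
\]
Now sum over the sublattices, and use $c_2(S)=12\chi-K^2$. Each blow up adds a factor $\Theta_\ell/\eta^r$, which transforms by the sum over $I$ of \eqref{rank1}.
\end{proof}

\end{document}
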